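\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\HF}{\mathrm{HF}}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{CorollaryB}{Corollary B}
\newtheorem*{CorollaryC}{Corollary C}
\newtheorem*{Question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
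\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\title{On tall automorphism towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group whose automorphism tower has height at least $\beth_\omega$. Hence, in contrast to the centerless case, the height of the automorphism tower of a group cannot be bounded by any finite iteration of cardinal exponentiation. As an application we show that Hamkins' theorem on the termination of automorphism towers is not provable in Zermelo set theory with choice, even for finitely generated groups.

\medskip
\noindent{\bf 2020 Mathematics Subject Classification.} Primary: 20F28; Secondary: 20E36, 03E30.
\end{abstract}

\maketitle

\section{Introduction}
When a construction can be applied to its own output, one would like to know whether the iteration stops and how long this takes. A classical instance in group theory is the passage from a group to its automorphism group. For centerless groups the original group keeps control over all later steps of this process. We show that a non-trivial center can destroy this control.

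\subsection{The height of the automorphism tower}
The \emph{automorphism tower} of a group $G$ is the direct system defined by $G_0=G$ and $G_{\alpha+1}=\Aut(G_\alpha)$, where $G_\alpha\to G_{\alpha+1}$ sends an element to its inner automorphism and direct limits are taken at limit ordinals. The \emph{height} $\tau(G)$ is the least $\alpha$ for which $G_\alpha\to G_{\alpha+1}$ is an isomorphism. We write $\beth_0=\aleph_0$, $\beth_{n+1}=2^{\beth_n}$ and $\beth_\omega=\sup_n\beth_n$.

Let us first recall what is known if $G$ is centerless. Wielandt \cite{Wielandt} proved that $\tau(G)$ is finite for finite $G$. For infinite $G$, Thomas \cite{Thomas1,Thomas2} proved that $|G_\alpha|\leq 2^{|G|}$ for all $\alpha$, that $\tau(G)<(2^{|G|})^+$, and that $\tau(G)$ is countable if $G$ is finitely generated. Tall towers within these bounds were constructed in \cite{JST} and \cite{Shelah}. Recently Halevi and Kaplan \cite{HK} found, for each infinite $\kappa$, a centerless group of cardinality $\kappa$ with height $\kappa^+$.

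For arbitrary groups, Hamkins \cite{Hamkins1} showed that the tower terminates. His argument uses the axiom of replacement and gives no estimate in terms of cardinal arithmetic. In \cite{Hamkins2} he points out that the available upper bound is essentially the next inaccessible cardinal and asks how tall these towers can be; see also \cite[Chapter 5]{ThomasBook}. In view of Thomas' theorem, the basic form of this problem is the following.

\begin{Question}
Is $\tau(G)$ bounded by a finitely iterated exponential of $|G|+\aleph_0$?
\end{Question}

The answer is negative, already for finitely generated groups.

\begin{TheoremA}
There is a finitely generated group $G$ such that $\tau(G)\geq\beth_\omega$ and $|G_\alpha|\geq\beth_\omega$ for all $\alpha\geq\omega^2$.
\end{TheoremA}

\begin{CorollaryB}
None of the three bounds of Thomas extends to groups with center. Moreover, no cardinal obtained from $|G|+\aleph_0$ by finitely many applications of $\kappa\mapsto 2^\kappa$ and $\kappa\mapsto\kappa^+$ bounds the height of the tower, or the size of its last group, for all finitely generated $G$.
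\end{CorollaryB}

We do not determine the exact supremum of the heights, and our method does not apply to finite groups.

\subsection{The axiom of replacement}
Let ZC denote Zermelo set theory with choice, that is, ZFC without replacement. Friedman \cite{Friedman} showed that Borel determinacy is not provable in ZC. Theorem A gives a statement of the same kind in group theory.

\begin{CorollaryC}
It is not provable in {\rm ZC} that the automorphism tower of every finitely generated group terminates.
\end{CorollaryC}

\subsection*{Structure of the proof of Theorem A}
We build on the way M\"oller and Varghese \cite{MV} analyze automorphism groups of graph products. They control the centerless part by taking commutators with inner automorphisms, and they isolate the effect of the center in a split exact sequence whose kernel consists of central transvections. We use this kernel as a source of growth.

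Our group is a product $F\times M$ with $M$ centerless. The tower of $F$ has a non-trivial center $J$ of exponent $2$ at all the stages we need. If the tower of $M$ reaches a group whose largest elementary abelian $2$-quotient is $T$, then the central transvections $\Hom(T,J)$ appear in the next step. For suitable $T$ they develop into a new centerless direct factor. Its tower in turn reaches a quotient $T'$ of cardinality $2^{|T|}$, and so on. Within each factor we use Thomas' method of converting normalizer towers into automorphism towers \cite{Thomas1,JST}.

\subsection*{Structure of the paper}
Chapter 2 collects the basic tools. The group $F$ is constructed in Chapter 3. In Chapter 4 we show how a new factor arises, and in Chapter 5 we make it produce its successor. Chapter 6 contains the proof of Theorem A and Chapter 7 the proofs of the corollaries.

\section{Characteristic subgroups and central transvections}
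In this chapter we fix notation, state the results we cite and prove three lemmas.

We write $A^{(I)}$ for a direct sum and $A^I$ for a direct product of copies of $A$. For $Q\leq X$ the \emph{normalizer tower} $N^\alpha_X(Q)$ starts at $Q$, takes normalizers at successor steps and unions at limits. We let $\ab(G)$ be the quotient of $G$ by the subgroup generated by all squares, and call $G$ \emph{$2$-perfect} if $\ab(G)=0$. The \emph{width} of $G$ is at most $n$ if every element is a product of $n$ squares. A commutator is a product of three squares, width is subadditive in extensions, and a common bound on the width passes to direct products. A $3$-group, meaning a group whose elements have $3$-power order, has width at most $1$.

Let $V$ be a $G$-module and $N\trianglelefteq G$. We use the following standard facts.
\begin{itemize}
\item[(H1)] If $V^N=0=H^1(N,V)$, then $H^1(G,V)=0$.
\item[(H2)] If $N$ acts trivially, then every cocycle $G\to V$ restricts to a $G$-equivariant homomorphism $N\to V$. If there is no non-zero such homomorphism, then $H^1(G,V)=H^1(G/N,V)$.
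\item[(H3)] If $G$ is free and $H^1(G,V)=0$, then the same holds for every quotient of $V$.
\end{itemize}
Further, we need three results from the literature.
\begin{itemize}
\item[(L1)] Every countable group is isomorphic to $\Out(S)$ for some finitely generated non-abelian simple group $S$ \cite{Minasyan}.
\item[(L2)] Every automorphism of an infinite-dimensional vector space over a field is a product of four involutions \cite{dSP}.
\item[(L3)] Every infinite structure in a finite relational language can be coded, by attaching finite graphs to elements and tuples, in a graph without isolated vertices that has the same cardinality and the same automorphism group. The coding respects embeddings and directed unions \cite[\S 5.5]{Hodges}.
\end{itemize}

The first lemma is the classical commutator argument, which is used in \cite[\S 2]{MV} for the group of inner automorphisms.

\begin{lemma}\label{cocycle}
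Let $N\leq G\leq E$, where $N$ is normal in $E$ and $C=C_E(N)$ is abelian. If a homomorphism $\varphi\colon G\to E$ is the identity on $N$, then $d(g)=\varphi(g)g^{-1}$ defines a cocycle $G\to C$. If $d$ is a coboundary, then $\varphi$ is conjugation by an element of $C$.
\end{lemma}
\begin{proof}
For $n\in N$ we have $\varphi(g)n\varphi(g)^{-1}=\varphi(gng^{-1})=gng^{-1}$, so $d(g)\in C$. The remaining assertions follow from the definitions.
\end{proof}

The second one is our version of the split exact sequence in \cite[\S 3]{MV}.

\begin{lemma}\label{product}
Let $F$ have a non-abelian simple normal subgroup $S$ with abelian centralizer. Let $M$ be a centerless group with no normal subgroup isomorphic to $S$. Then
$$\Aut(F\times M)=\Hom(M,Z(F))\rtimes(\Aut(F)\times\Aut(M)).$$
\end{lemma}
\begin{proof}
Put $C=C_F(S)$. A second normal copy of $S$ would lie in the centralizer $C\times M$ of $S$ and hence, being perfect, in $M$. Thus $S$, $C\times M$ and $C=Z(C\times M)$ are characteristic. So is $F$, since $F/C$ is the centralizer of $M$ in $F/C\times M$. We obtain a split epimorphism onto $\Aut(F)\times\Aut(M)$. Its kernel consists of the maps $(f,m)\mapsto(fz(m),m)$ with $z\in\Hom(M,Z(F))$.
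\end{proof}

For a $\Lambda$-module $W$ we define $W_0=0$ and $W_{\alpha+1}/W_\alpha=(W/W_\alpha)^\Lambda$, with unions at limits. The normalizer tower of $\Lambda$ in $W\rtimes\Lambda$ is then $W_\alpha\rtimes\Lambda$. The next lemma provides towers of length at least $\kappa^+$; automorphism towers of this length for groups of size $\kappa$ are due to \cite{HK}.

\begin{lemma}\label{long}
Let $p$ be a prime, $\Omega$ an infinite set, $\Lambda=\F_p^{(\Omega)}$ and $W=\F_p^\Lambda$. Then $W_\alpha\neq W_{\alpha+1}$ for all $\alpha<|\Omega|^+$.
\end{lemma}
\begin{proof}
Let $W_\infty=\bigcup_\alpha W_\alpha$. For $\xi\in\Omega$ let $x_\xi$ be the coordinate function and $\partial_\xi$ the difference operator. Then $f\in W_\infty$ if and only if all $\partial_\xi f\in W_\infty$. If $g\in W_\alpha$ does not depend on $x_\xi$, then $x_\xi g\in W_\infty$, by induction on $\alpha$.

We claim that for $\alpha<|\Omega|^+$ there is $f_\alpha\in W_\infty\setminus W_\alpha$ depending only on a prescribed set of $|\Omega|$ coordinates. Take $f_0=1$. For $\alpha>0$ choose the $f_\beta$, $\beta<\alpha$, on disjoint sets of coordinates, choose further distinct coordinates $\xi_\beta$, and put $f_\alpha=\sum_{\beta<\alpha}x_{\xi_\beta}f_\beta$. This sum is finite at each point of $\Lambda$, and $f_\alpha\in W_\infty$ by the first paragraph. Since $\partial_{\xi_\beta}f_\alpha=f_\beta\notin W_\beta$ for all $\beta<\alpha$, we have $f_\alpha\notin W_\alpha$.
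\end{proof}

\section{A tower with a long-lived center}
This chapter is devoted to the following proposition. Apart from $F$ and $S$, its notation is local to the chapter.

\begin{proposition}\label{fuel}
There are a finitely generated group $F$ and a non-abelian simple group $S$, with $\Out(S)$ containing a non-abelian free group, such that
\begin{enumerate}
\item $S$ is normal in every $F_\alpha$, and its centralizer is an elementary abelian $2$-group,
\item all automorphisms of $F_\alpha$ are inner if $\alpha\geq2$,
\item $Z(F_\alpha)$ is infinite for every successor ordinal $3\leq\alpha<\omega_1$.
\end{enumerate}
\end{proposition}

We need two modules. Let $\Lambda$ be a free group of countably infinite rank and let $\mathcal O$ be the ring of functions $\Lambda\to\F_8$ that are constant outside a finite set. Put $W=\F_2^\Lambda$ and $V=W\oplus\F_8^\Lambda$. The countable group $C=\mathcal O\rtimes(\mathcal O^\times\rtimes\Lambda)$ acts on $V$, where $\Lambda$ acts by translations and
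$$r\cdot(w,v)=(w+\Tr(rv),v),\qquad \mu\cdot(w,v)=(w,\mu v)\qquad(r\in\mathcal O,\ \mu\in\mathcal O^\times).$$
The transposes of these maps preserve finite supports. Hence $V=\Hom(T_0,\F_2)$ for a countable $\F_2C$-module $T_0$.

By Lemma \ref{long}, applied to the functions that factor through $\ab(\Lambda)$, we have $W_\alpha\neq W_{\alpha+1}$ for $\alpha<\omega_1$. Further, $W_\alpha\neq W$ for all $\alpha$, since the submodule of finitely supported functions has no non-zero fixed vector.

\begin{lemma}\label{moduleV}
Let $W'<W$ be a proper $\Lambda$-submodule. Then $(V/W')^C=(W/W')^\Lambda$, we have $H^1(C,V/W')=0$, and the only automorphism of the $C$-module $V/W'$ is the identity.
\end{lemma}
\begin{proof}
Let $\zeta\in\mathcal O^\times$ be a constant of order $7$. Its fixed space is $W/W'$, which gives the first claim.

Let $d$ be a cocycle. We may assume $d(\zeta)=0$, so that $d(\zeta g\zeta^{-1})=\zeta d(g)$. Then $d$ maps $\mathcal O^\times\rtimes\Lambda$ into $W/W'$, and it vanishes on $\mathcal O^\times$, which has exponent $7$. On $\mathcal O$, the second component of $d$ is additive and intertwines multiplication by $\zeta^{-1}$ with multiplication by $\zeta$. These have different minimal polynomials over $\F_2$, so this component is zero. The first component is then additive and $\zeta$-invariant, hence zero. Finally, $H^1(\Lambda,W/W')=0$ by Shapiro's lemma and (H3).

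A module automorphism $\varphi$ commutes with $\zeta$ and so preserves both summands. It commutes with the elements of $\mathcal O^\times$ supported at one point and with $\Lambda$, so it acts on $\F_8^\Lambda$ as a scalar $\lambda$. Commuting with $1\in\mathcal O$ gives $\varphi(\Tr(v)+W')=\Tr(\lambda v)+W'$. If $\lambda\neq1$, then $\Tr(v)$ and $\Tr(\lambda v)$ can be prescribed independently, which forces $W'=W$. Thus $\lambda=1$ and $\varphi=id$.
\end{proof}

The second module serves only to keep a center alive during the first step. Let $\Delta=\Z/3\Z*\Z/3\Z$ map onto the group $\F_8^\times\rtimes\Aut(\F_8)$ of order $21$. The kernel $\Delta_0$ is free of finite rank, and $U=\F_8$ is a $\Delta$-module.

\begin{lemma}\label{moduleP}
There are countable $\F_2\Delta$-modules $U<U'\leq P_0$ with $P_0^{\Delta_0}=U$, $(P_0/U)^\Delta=U'/U\cong\F_2$ and $(P_0/U')^\Delta=0$, such that $H^1(\Delta_0,-)$ and $H^1(\Delta,-)$ vanish on all quotients of $P_0$.
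\end{lemma}
\begin{proof}
Let $I$ be the injective hull of $U$. Then $H^1(\Delta_0,I)=0$, and $I^{\Delta_0}=U$ because this module is semisimple. A countable module admits only countably many cocycles of $\Delta_0$. Closing $U$ off in $\omega$ steps thus gives a countable submodule $P_0\leq I$ with $H^1(\Delta_0,P_0)=0$. The last claim follows from (H3), as $\Delta_0$ has odd index. The spaces of cocycles and coboundaries $\Delta\to U$ have dimensions $2+2$ and $3$. Hence $(P_0/U)^\Delta\cong H^1(\Delta,U)\cong\F_2$, which defines $U'$. Finally, $(P_0/U')^\Delta$ embeds in $\Hom(\Delta,\F_2)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fuel}]
Let $J=\F_2^3$ and $B=\GL(J)$. Recall that $\End(J)=\F_2\oplus\St$, where the Steinberg module $\St$ is projective and absolutely irreducible of dimension $8$. Put $P=P_0\otimes J$ and $T=T_0\otimes J$.

The block upper triangular matrices over $\F_2[t]$ with diagonal blocks $1$, $\SL_3(\F_2[t])$, $1$ form a finitely generated perfect group $R_1$ with a central subgroup $\F_2[t]$. So $R_1^{(\Delta\times B)}$ has a central free $\F_2[\Delta\times B]$-module of infinite rank. Mapping this module onto $P$, we obtain a perfect quotient $R$ with an action of $\Delta\times B$ and with $P\leq Z(R)$. Let $D=\Alt(5)^{(B\times C)}$ and define
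$$Q_0=(R\times\Alt(5))\rtimes\Delta_0\ \leq\ Q_1=(R\times T\times D)\rtimes\Delta\ \leq\ Q_2=(R\times T\times D)\rtimes(\Delta\times B\times C).$$
Here $\Alt(5)$ is one coordinate of $D$, and all unspecified actions are trivial. The group $Q_0$ is finitely generated, and $Q_{i+1}$ is the normalizer of $Q_i$ in $Q_2$. By (L1) choose $S$ with $\Out(S)=Q_2/P$. Let $K_i$ be the fiber product of $\Aut(S)$ and $Q_i$ over $\Out(S)$, and put $F=K_0$. In all the groups below $S$ has abelian centralizer and is therefore characteristic.

Let $i\leq1$ and let $P'\leq P$ be a submodule. Up to conjugation by $K_{i+1}$, an automorphism of $K_i/P'$ is the identity on $S$, so Lemma \ref{cocycle} gives a cocycle with values in $P/P'$. It vanishes on the perfect kernel of $K_0\to\Delta_0$, respectively $K_1\to T\times\Delta$. By Lemma \ref{moduleP} we have $H^1(\Delta_0,P)=0$ and $H^1(T\times\Delta,P/(U\otimes J))=\Hom(T,J)$. Hence
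$$F_1=K_1/(U\otimes J),\qquad F_2=\Hom(T,J)\rtimes K_2/(U'\otimes J),$$
and $\Hom(T,J)=V\oplus(V\otimes\St)$.

We claim that all automorphisms of $F_2/W_\beta$ are inner. The centralizer of $S$ is
$$V/W_\beta\ \oplus\ (V\otimes\St)\ \oplus\ P'',\qquad P''=(P_0/U')\otimes J,$$
and the quotient by it is $\Aut(S)$. So we may assume that the automorphism is the identity on $S$. It then acts on the centralizer as a module automorphism. The three summands are isotypic for $B$ of different types and are thus preserved. The automorphism is trivial on the first two by Lemma \ref{moduleV}. Its cocycle vanishes on the perfect preimage of $R\times D$, which contains $P''$. By (H2) it also vanishes on $T$, since $T$ has $B$-type $J$, is centralized by $\Delta$, and $(P'')^\Delta=0$. It remains to see that $H^1(\Delta\times B\times C,-)$ vanishes on the summands. For the first use (H2) and Lemma \ref{moduleV}. For the other two use (H1) with $B$ and $\Delta$, respectively.

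The center of $F_2/W_\beta$ is $W_{\beta+1}/W_\beta$. By induction $F_{2+\beta}=F_2/W_\beta$, which proves (i) and (ii). Since $H^1(\Lambda,W/W_\beta)=0$, we have $W_{\beta+2}/W_{\beta+1}\cong\Hom(\Lambda,W_{\beta+1}/W_\beta)$. This gives (iii).
\end{proof}

\section{From central transvections to a new factor}
In this chapter we associate to a graph $\Gamma$ a module $T$. We show that, under suitable conditions, $\Hom(T,J)$ develops in five steps into a direct factor whose tower follows a normalizer tower in $\Aut(\Gamma)$. All intermediate groups have to be $2$-perfect, since otherwise further transvections would appear. This is the reason for the odd primes below.

\subsection*{An abelian group defined by a graph}
Let $\Gamma$ be an infinite graph without isolated vertices. Let $\Gamma^*$ be the cone over $\Gamma$ with apex $v_0$, and let $I$ be the set of all vertices and edges of $\Gamma^*$. In $(\Q_3/3\Z_3)^{(I)}$ we identify $y\in I$ with the element of order $3$ whose only non-zero entry is $1$ at $y$. Define
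$$\mathcal C=\langle v+w+e\mid e=\{v,w\}\text{ an edge of }\Gamma^*\rangle,\qquad A=(\Q_3/3\Z_3)^{(I)}/\mathcal C.$$
Let $c\in A$ be the image of $v_0$. We let $A$ act on itself by translations and denote by $\Sigma$ the centralizer of $c$ in $\mathrm{Sym}(A)$. The groups $\Aut(\Gamma)$ and $R=(1+3\Z_3)^I$ act faithfully on $A$ and lie in the stabilizer $\Aut(A,c)$ of $c$. Let $R_0=(4^{\Z[1/2]})^{(I)}\leq R$.

\begin{lemma}\label{graph}
\begin{enumerate}
\item $C_\Sigma(A)=A$ and $N_\Sigma(A)=A\rtimes\Aut(A,c)$.
\item The centralizer of $R_0$ in $\Aut(A,c)$ is $R$.
\item For $Q\leq\Aut(\Gamma)$ we have $N_\Sigma(ARQ)=AR\,N_{\Aut(\Gamma)}(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds since $A$ is abelian and regular.

A combination of $m$ generators of $\mathcal C$ with non-zero coefficients has $m$ non-zero edge coordinates. For $m=2$ and $m=3$ it also has at least two, respectively one, non-zero vertex coordinates. So up to sign the generators are the only non-zero elements of $\mathcal C$ with support of size at most $3$. In particular each coordinate group embeds in $A$. Call its image $A_y$.

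Suppose that $\varphi\in\Aut(A,c)$ permutes the $A_y$. Then $\varphi$ lifts to a monomial matrix with entries in $\Z_3^\times$ that preserves $\mathcal C$. It permutes the triples $\{v,w,e\}$, and the vertices are the elements of $I$ lying in more than one triple. So it induces an automorphism of $\Gamma^*$. As $\Gamma^*$ is connected, all entries are congruent modulo $3$. Now $\varphi(c)=c$ shows that $v_0$ is fixed and that the entries lie in $1+3\Z_3$. Hence $\varphi\in R\rtimes\Aut(\Gamma)$.

Each $A_y$ has the form $(g-1)A$ with $g\in R_0$, which gives (ii). For (iii), the linear part $g$ of an element of an abelian normal subgroup of $ARQ$ satisfies $(g-1)^2=0$. Being monomial, it is trivial. So $A$ is characteristic in $ARQ$. Further, the elements $g\in RQ$ of infinite order with $(g-1)A\cong\Q_3/\Z_3$ are exactly the non-trivial elements of $R$ supported at one point. Thus an element of $\Aut(A,c)$ normalizing $RQ$ permutes the $A_y$, and (iii) follows.
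\end{proof}

\subsection*{The module $T$}
Let $T$ be the ring of finitely supported functions $f\colon A\to\F_8$ with $f(a+c)=f(a)^2$. It is a direct sum of fields $T_x\cong\F_8$, indexed by $x\in A/\langle c\rangle$, and $\Sigma$ is its group of ring automorphisms. Put $\Theta=\bigoplus T_x^\times$ and $\widehat\Theta=\prod T_x^\times$. Fix once and for all a function $\mu_0\colon\Q_3/3\Z_3\to\F_8\setminus\F_2$ with $\mu_0(t+1)=\mu_0(t)^2$. The sum of the coordinates is well defined on $A$. Composing it with $\mu_0$ gives an element $\mu\in\widehat\Theta$ such that $\mu-1$ is invertible.

Let $H\leq\Aut(\Gamma)$ be an elementary abelian $3$-group. We define $\Z[1/2]$-modules
$$K_4=H,\qquad K_3=R_0,\qquad K_2=A,\qquad K_1=\Theta\times\F_7[K_2K_3K_4]$$
and put $L=K_1\rtimes(K_2\rtimes(K_3\rtimes K_4))$. Sending the generator of the free module $\F_7[K_2K_3K_4]$ to $\mu$ defines a homomorphism $L\to\widehat\Theta\rtimes\Sigma$, so $L$ acts on $T$. We call $(T,L)$ the \emph{pair of $(\Gamma,H)$}. The groups $T,K_1,\dots,K_4$ and all the actions respect embeddings and directed unions of $(\Gamma,H)$.

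Now let $J$ be an infinite elementary abelian $2$-group. Then $V=\Hom(T,J)$ is the product of the \emph{blocks} $U_x=\Hom(T_x,J)$, which are infinite-dimensional $T_x$-vector spaces. Define
$$V^0=\bigoplus_xU_x,\qquad N=V\rtimes\prod_x\GL_{T_x}(U_x),\qquad E=N\rtimes\Sigma.$$
Through its action on $V$ we regard $\widehat\Theta$ as a subgroup of $N$. An involution in $\GL_{T_x}(U_x)$ is a direct sum of unipotent Jordan blocks of size at most $2$ and hence a commutator. Every element of $V$ is a commutator with $\mu$. By (L2), the width of $N$ is bounded by an absolute constant. The same holds for $NAR$, since $A$ and $R$ are $2$-divisible.

\subsection*{Automorphisms and normalizers}
Let $S_0$ be a non-abelian simple group, and put $N_0=S_0$ and $E_0=\Aut(S_0)$. For $i\geq1$ let $T_i,V_i,N_i,E_i,\dots$ be the objects defined by data $(\Gamma_i,H_i,J_i)$, where the graphs $\Gamma_i$ have pairwise distinct cardinalities.

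\begin{definition}
Let $M$ be a subgroup of $E_0\times\dots\times E_n$ or of $\prod_{i<\omega}E_i$. We call $M$ \emph{full} if it contains each $N_i$ and is transitive on the blocks of each $V_i$. We call $M$ \emph{tame} if conjugation is an isomorphism from its normalizer to $\Aut(M)$ and $S_0$ is its only non-abelian simple normal subgroup. Note that tame groups are centerless.
\end{definition}

\begin{lemma}\label{tame}
\begin{enumerate}
\item Full groups are tame.
\item Let $Y\leq E_0\times\dots\times E_{n-1}$ be full. Let $\rho\colon Y\to\widehat\Theta_n$ be a homomorphism whose image contains $\Theta_n$, and assume $H^1(Y,V_n)=0$. Then $M=\{(y,v\rho(y))\mid y\in Y,\ v\in V_n\}$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat both cases together, calling the index $n$ in (ii) exceptional and the other indices $i\geq1$ ordinary. Since the $N_i$ are perfect, $M$ contains $N_i$ for all non-exceptional $i$. The centralizer of $S_0\times\bigoplus V_i^0$ in $\prod E_i$ is $\prod V_i$. It follows that $M$ has trivial centralizer, that $S_0$ is its only non-abelian simple normal subgroup, and that all other minimal normal subgroups lie in $\prod V_i$. Taking commutators with elements that act as a scalar on a single block, we see that these are the $V_i^0$ for ordinary $i$ and the lines in the blocks of the exceptional $V_n$.

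So $\varphi\in\Aut(M)$ preserves $S_0$ and the exceptional $V_n^0$, and it permutes the ordinary $V^0_i$. On the exceptional $V_n^0$ it normalizes $\rho(Y)$, whose isotypic components are the blocks. Hence it permutes these blocks semilinearly. Let $i$ be ordinary. If $[V_i^0,m]$ is finite, then $m$ preserves each block and acts linearly on it. Thus the subgroups of order $8$ of the form $[V_i^0,m]$ are exactly the lines in the blocks. Therefore $\varphi$ maps blocks to blocks and lines to lines, so it is semilinear on each block. It preserves $V_i^0$, since the number of blocks determines $i$.

After conjugating by an element of $\prod E_i$, we obtain an embedding of $M$ that is the identity on $S_0\times\bigoplus V_i^0$. Lemma \ref{cocycle} gives cocycles $d_i\colon M\to V_i$. For $v\in V_i$ and $\theta\in\Theta_i$ we have $(\theta-1)d_i(v)=d_i((\theta-1)v)=0$, as $(\theta-1)v\in V_i^0$. So $d_i$ factors through $M/V_i$. For the exceptional index, $H^1(M/V_n,V_n)=0$ by assumption. For ordinary $i$, the group $\Theta_i$ is normal in $M/V_i$ and has no non-zero fixed vector, and $H^1(\Theta_i,V_i)=\prod_xH^1(\Theta_i,U_x)=0$. So (H1) applies. Hence all $d_i$ are coboundaries, and $\varphi$ is a conjugation.
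\end{proof}

In the next proposition we omit the index $n$ from the objects defined by $(\Gamma_n,H_n,J_n)$.

\begin{proposition}\label{five}
Let $Y_0\leq E_0\times\dots\times E_{n-1}$ be full, with normalizer tower $Y_0\leq Y_1\leq\dots$. Let $\rho\colon Y_5\to L$ be a homomorphism such that
\begin{itemize}
\item[(a)] $\rho(Y_0)=1$ and $\rho(Y_j)=K_1\cdots K_j$ for $1\leq j\leq4$,
\item[(b)] $\ab(Y_0)\cong T$ as a $Y_1$-module, and $Y_1,\dots,Y_4$ are $2$-perfect,
\item[(c)] the kernel of the action of $Y_1/Y_0$ on $T$ is $2$-perfect.
\end{itemize}
Put $M_1=\Hom(Y_0,J)\rtimes\Aut(Y_0)$ and $M_{j+1}=\Aut(M_j)$. Then $Y_0\leq M_1\leq\dots\leq M_5$ is a chain in $E_0\times\dots\times E_n$, the groups $M_1,\dots,M_4$ are tame and $2$-perfect, and
$$M_5=Y_5\times NAR\,C_{\Aut(\Gamma)}(H).$$
\end{proposition}
\begin{proof}
We also write $\rho$ for the composite $Y_5\to L\to E$. For $D\leq E$ normalized by $\rho(Y_5)$ put
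$$M(Y_j,D)=\{(y,d\rho(y))\mid y\in Y_j,\ d\in D\}.$$
For $j\leq4$ this group is normalized by all $(y,\rho(y))$ with $y\in Y_{j+1}$. Hence its normalizer is $M(Y_{j+1},D')$, where
\begin{equation}\label{step}
D'=\{a\in N_E(D)\mid [a,\rho(Y_j)]\subseteq D\}.
\end{equation}

By Lemma \ref{tame}(i) and (b) we have $M_1=V\rtimes Y_1=M(Y_1,V)$. A generator of $T_x^\times$ has different minimal polynomials on $T_x$ and on $U_x$, so there is no non-zero $\Theta$-equivariant map $T\to V$. By (H2), (c) and (H1) we get $H^1(Y_1,V)=H^1(\rho(Y_1),V)=0$. So $M_1$ is tame by Lemma \ref{tame}(ii). It is $2$-perfect, because $Y_1$ is and $V=(\mu-1)V$.

The centralizer of $\Theta$ in $E/V$ is $N/V$. Starting from $D_1=V$, formula \eqref{step}, condition (a) and Lemma \ref{graph} now give
$$D_2=N,\qquad D_3=NA,\qquad D_4=NAR,\qquad D_5=NAR\,C_{\Aut(\Gamma)}(H).$$
For $j\geq2$ the group $M(Y_j,D_j)$ is full, since $A\leq\rho(Y_j)$ is transitive on the blocks. By induction it equals $M_j$. It is $2$-perfect for $j\leq4$. Finally, $H$ is abelian, so $\rho(Y_5)\leq D_5$ and $M(Y_5,D_5)=Y_5\times D_5$.
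\end{proof}

\section{Normalizer towers with a prescribed quotient}
We now need a graph whose normalizer tower satisfies the hypotheses of Proposition \ref{five} for a larger graph. First we show that a normalizer tower can pick out a freely generated group from its completion. Then we use this to pass from a set to its power set.

\subsection*{Presentations}
Given sets of \emph{letters} $Z_0,\dots,Z_4,Z_r$, define
$$\Phi=\Phi_1\rtimes(\Phi_2\rtimes(\Phi_3\rtimes\Phi_4)),$$
where $\Phi_i$ is the free $\Z[1/2][\Phi_{i+1}\cdots\Phi_4]$-module on $Z_i$. Let $\Phi_0$ and $\Phi_r$ be the free $\F_2[\Phi]$-modules on $Z_0$ and $Z_r$.

\begin{definition}
A \emph{presentation} $Z$ consists of such sets of letters and a map $u\colon Z_r\to\Phi_0$, which we extend linearly to $\Phi_r$. Morphisms are maps of letters that preserve the sorts and commute with $u$. We say that $Z$ \emph{presents} a pair $(T,L)$ if there are a homomorphism $\Phi\to L$ mapping each $\Phi_i$, $1\leq i\leq4$, onto $K_i$ and an equivariant isomorphism $\Phi_0/u(\Phi_r)\to T$.
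\end{definition}

The group $\Alt(4)=\F_4\rtimes\F_4^\times$ acts on $\Phi_0\oplus(\Phi_r\otimes\F_4)$. Here $\F_4^\times$ acts by scalars on the second summand, and $a\in\F_4$ acts by $(m,n\otimes x)\mapsto(m+\Tr(ax)u(n),n\otimes x)$. Put
$$\Pi(Z)=\big(\Phi_0\oplus(\Phi_r\otimes\F_4)\big)\rtimes(\Alt(4)\times\Phi).$$
It has the normal subgroups $\Pi^{-1}=1$, $\Pi^0=\ker(\Pi\to\Phi)$ and $\Pi^j=\Pi^0\Phi_1\cdots\Phi_j$. By construction $\ab(\Pi^0)=\Phi_0/u(\Phi_r)$.

Suppose that $Z$ presents $(T,L)$. The elements of $\Phi_r\otimes\F_4$ and of $u(\Phi_r)$ are commutators, we have $T=(\mu-1)T$, and $\Phi_1,\dots,\Phi_4$ are $2$-divisible. So the width of $\Pi^j$ is bounded by an absolute constant for $j\geq1$.

Each $g\in\Pi(Z)$ lies in $\Pi(Z')$ for a smallest subpresentation $Z'=\supp(g)$. It consists of the letters occurring in $g$ and in their images under $u$. The number $\|g\|$ of these letters is finite and subadditive in $g$. A morphism $f$ satisfies $\supp(f(g))\subseteq f(\supp(g))$.

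Now let $Z$ be the inverse limit of a directed system of presentations $Z^k$, and put $\Pi_k=\Pi(Z^k)$ and $\widehat\Pi=\varprojlim\Pi_k$. Finitely many letters of $Z$ stay distinct in some $Z^k$. Hence $\Pi(Z)$ embeds in $\widehat\Pi$ and meets $\varprojlim\Pi_k^j$ in $\Pi^j(Z)$. Moreover,
\begin{equation}\label{bounded}
\Pi(Z)=\{(g_k)\in\widehat\Pi\mid\sup\nolimits_k\|g_k\|<\infty\}.
\end{equation}
Indeed, beyond an index where $\|g_k\|$ is maximal, the supports map isomorphically onto one another. Their limit is a finite subpresentation $Z'$ of $Z$, and $(g_k)\in\Pi(Z')$.

\begin{proposition}\label{tower}
There are a countable $3$-group $\Lambda$ and groups $X_k\to\Lambda\times\Pi_k$ with subgroups $Q_k$ that have the following property. Let $X\leq\prod X_k$ consist of the families with compatible images in the groups $\Lambda\times\Pi_k$, let $Q=X\cap\prod Q_k$, and let $\pi\colon X\to\widehat\Pi$ be the projection. Then $\ker\pi$ is a $3$-group,
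$$\pi(N_X^\alpha(Q))=1\quad(\alpha\leq\omega+1),\qquad \pi(N_X^{\omega+2+j}(Q))=\Pi^j(Z)\quad(0\leq j\leq4),$$
and the tower is constant from $\omega+6$ on.
\end{proposition}
\begin{proof}
We first describe a building block. Let $\overline\Pi_k$ be quotients of the $\Pi_k$ and let $O$ be a countable linear order. Put
$$B=\prod_k\F_3[\overline\Pi_k],\qquad D_k=\F_3[\overline\Pi_k]^{(O)},\qquad D=\prod_kD_k\leq B^O.$$
For $\gamma<\beta$ in $O$, consider the transvection that adds the coordinate $\beta$ to the coordinate $\gamma$. These transvections generate a locally finite $3$-group $\Lambda_O$, whose action commutes with that of $\widehat\Pi$. Let $\Xi\leq D$ be $\Lambda_O$-invariant, and let $\Xi[\gamma]\leq B$ be its intersection with the copy of $B$ at $\gamma$. Then
\begin{equation}\label{rule}
[d,\Lambda_O]\subseteq\Xi\iff d_\beta\in\bigcap_{\gamma<\beta}\Xi[\gamma]\ \text{ for all }\beta\in O.
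\end{equation}
Given $\Xi_0$, we define $\Xi_{\alpha+1}$ from $\Xi_\alpha$ by this condition and take unions at limits. We use six such blocks.

In the first one, $\overline\Pi_k=\Pi_k$ and $O$ is the set of negative integers. Let $B_n\leq B$ consist of the families supported on elements $g$ with $\|g\|\leq n$, let $B_\infty=\bigcup B_n$, and put $\Xi_0=\{d\mid d_{-n}\in B_n\text{ for all }n\}$. By \eqref{rule} we have $\Xi_m[-n]=B_{n+m}$ for finite $m$. Hence $\Xi_\alpha=D\cap B_\infty^O$ for all $\alpha\geq\omega+1$. The stabilizer of this group in $\widehat\Pi$ is $\Pi(Z)$, by subadditivity and by \eqref{bounded} applied to the translates of $(1)_k$.

The other blocks are indexed by $0\leq j\leq4$. Here $\overline\Pi_k=\Pi_k/\Pi_k^{j-1}$ and $O$ is the ordinal $\omega+1+j$. Let $B'\leq B$ consist of the families in which every coefficient of $1$ vanishes, and put $\Xi_0=D\cap(B')^O$. By \eqref{rule}, $\Xi_\alpha[\beta]$ is $B'$ for $\alpha\leq\beta$ and $B$ for $\alpha>\beta$. So for $\alpha<\omega+1+j$ the stabilizer of $\Xi_\alpha$ is $\varprojlim\Pi_k^{j-1}$, which acts trivially on the block. For $\alpha\geq\omega+1+j$ we have $\Xi_\alpha=D$.

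From now on let $D_k,D,\Xi_\alpha,\Lambda$ denote the products over the six blocks. Put $X_k=D_k\rtimes(\Lambda\times\Pi_k)$ and $Q_k=(\Xi_0\cap D_k)\rtimes\Lambda$. Then $X=D\rtimes(\Lambda\times\widehat\Pi)$ and $Q=\Xi_0\rtimes\Lambda$. For $d\in D$ and $g\in\widehat\Pi$, the element $dg$ normalizes a subgroup $\Xi\rtimes(\Lambda\times P)$ if and only if $g$ normalizes $\Xi$ and $P$ and $[d,\Lambda\times P]\subseteq\Xi$. By induction we obtain
$$N_X^\alpha(Q)=\Xi_\alpha\rtimes(\Lambda\times P_\alpha),$$
where $P_\alpha=1$ for $\alpha\leq\omega+1$ and $P_{\omega+2+j}=\Pi^j(Z)$. Indeed, $P_\alpha$ acts trivially on each block that is still growing at time $\alpha$, so it adds no condition to \eqref{rule}.
\end{proof}

\subsection*{Passing to the power set}
In what follows $\Omega$ is a set with a binary relation. Let $\Omega^+$ be the disjoint union of $\Omega$ and its power set, with the relation of $\Omega$ extended by membership. In $\Omega^+$, the subsets of $\Omega$ are exactly the elements at which no related pair starts. So if $\Omega$ is \emph{rigid}, that is, has no non-trivial automorphism, then so is $\Omega^+$.

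A \emph{pattern} is a set $P=\{1,\dots,m\}$ with a binary relation and a partition into \emph{points} and \emph{sets}. We require that no related pair starts at a set, and that any two sets are distinguished by a point related to just one of them. An \emph{instance} of $P$ is an embedding $P\to\Omega^+$ sending points to $\Omega$ and sets to subsets of $\Omega$. Every finite subset of $\Omega^+$ lies in the image of an instance.

\begin{definition}
A \emph{program} $\mathcal P$ is a set of natural numbers $\theta$, each equipped with a pattern $P_\theta$ and a sort in $\{0,\dots,4,r\}$. For a pattern $P$, let $Z[P]$ consist of the letters $(\theta,e)$, where $\theta$ has sort other than $r$ and $e\colon P_\theta\to P$ is an embedding of patterns. Each $\theta$ of sort $r$ is also equipped with an element $u_\theta\in\Phi_0(Z[P_\theta])$.
\end{definition}

A program defines a presentation $Z(\Omega)$. Its letters are the pairs $(\theta,f)$, with $f$ an instance of $P_\theta$, and $u(\theta,f)$ is the image of $u_\theta$ under $(\theta',e)\mapsto(\theta',f\circ e)$. For a finite set $k\subseteq\Omega$ we identify $(\theta,f)$ and $(\theta,f')$ if $f$ and $f'$ agree on points and $f(y)\cap k=f'(y)\cap k$ for all sets $y$. This gives presentations $Z^k$ with $Z(\Omega)=\varprojlim Z^k$. Here we use that a limit of instances is injective, because sets are distinguished by points.

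Let $X_k,Q_k,X,Q$ be the groups constructed in Proposition \ref{tower}, and let $\delta_k\in\F_3[X_k/Q_k]$ be the basis vector given by the coset $Q_k$. With $\Lambda_\Omega=\F_3^{(\Omega)}$ put
$$\widehat X=\Big(\prod_k\F_3[X_k/Q_k]\Big)\rtimes X,\qquad\widetilde X=\F_3^{\Lambda_\Omega}\rtimes\Lambda_\Omega,\qquad H(\Omega)=\bigoplus_k\langle\delta_k\rangle\times\Lambda_\Omega.$$
The centralizer of $H(\Omega)$ in $\widehat X\times\widetilde X$ is the product of the preimage of $Q$ and $W_1\rtimes\Lambda_\Omega$, where $W=\F_3^{\Lambda_\Omega}$.

\begin{lemma}\label{coding}
There are graphs $\Gamma(\Omega)$ without isolated vertices, of cardinality $|\Omega|+\aleph_0$, such that $\widehat X\times\widetilde X\leq\Aut(\Gamma(\Omega))$, with equality if $\Omega$ is rigid. The assignment $(\mathcal P,\Omega)\mapsto(\Gamma(\Omega),H(\Omega))$ is functorial for inclusions of programs and embeddings of $\Omega$. It takes these to embeddings and preserves directed unions.
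\end{lemma}
\begin{proof}
Let $\HF(\Omega)$ be the hereditarily finite sets over the urelements $\Omega$, with membership, a predicate for $\Omega$ and the relation of $\Omega$. It is rigid if $\Omega$ is. The group $\widehat X_k=\F_3[X_k/Q_k]\rtimes X_k$ is generated by the scalar multiples of the letters of $Z^k$, by $\Alt(4)$ and $\Lambda$, by the elements $1$ in the coordinates of $D_k$, and by $\delta_k$. These generators are naturally indexed by elements of $\HF(\Omega)$. On the disjoint union of the sets $\widehat X_k$ and $\F_3\times\Lambda_\Omega$ consider the following binary relations:
\begin{itemize}
\item for each $k$ and each generator, right multiplication by it on $\widehat X_k$;
\item for $k\subseteq k'$, the pairs in $\widehat X_k\times\widehat X_{k'}$ with the same image in $\Lambda\times\Pi_k$;
\item the map $(z,\lambda)\mapsto(z+1,\lambda)$, and for each $\xi\in\Omega$ all pairs $((z,\lambda),(z',\lambda+\xi))$.
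\end{itemize}
The permutations preserving all of them form the group $\widehat X\times\widetilde X$. The relations are indexed by $\HF(\Omega)$, so after adding $\HF(\Omega)$ to the structure they merge into one ternary relation. Now apply (L3).

Enlarging $\Omega$ or $\mathcal P$ turns $Z^k$ into a subpresentation of the new $Z^k$. This preserves $\|\cdot\|$ and membership in the groups $\Pi_k^j$. So $X_k$ embeds in the new $X_k$ and meets the new $Q_k$ in $Q_k$. We obtain embeddings of the groups $\widehat X_k$ and hence of the structures, compatible with the actions of $H$. Each element involves only finitely many elements of $\Omega$ and $\mathcal P$, so directed unions are preserved.
\end{proof}

\begin{proposition}\label{fixed}
There is a program such that, for every $\Omega$, the presentation $Z(\Omega)$ presents the pair of $(\Gamma(\Omega^+),H(\Omega^+))$.
\end{proposition}
\begin{proof}
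Given a program $\mathcal P$, write $T(\Omega)=K_0(\Omega),K_1(\Omega),\dots,K_4(\Omega)$ for the groups defined by $(\Gamma(\Omega),H(\Omega))$. They are functorial as in Lemma \ref{coding}, and they are countable if $\Omega$ is a pattern. We define a new program $\mathcal P'$. For each pattern $P$, each $0\leq i\leq4$ and each $a\in K_i(P)$, it has one element $\theta$ of sort $i$ with $P_\theta=P$. Evaluating $(\theta,e)$ as the image of $a$ under $e$ gives maps $\Phi_0(Z[P])\to T(P)$. For each $P$ and each $w$ in the kernel of this map, $\mathcal P'$ has one element $\theta$ of sort $r$ with $P_\theta=P$ and $u_\theta=w$.

Let $Z$ be the presentation defined by $\mathcal P'$ and $\Omega$. Evaluation maps $\Phi_i$ onto $K_i(\Omega^+)$ for $0\leq i\leq4$, compatibly with the actions, and it kills $u(\Phi_r)$. Conversely, let $w\in\Phi_0$ evaluate to $0$. Its finitely many letters factor through a single instance $P\to\Omega^+$, so $w$ is the image of some $w'\in\Phi_0(Z[P])$. As $T(P)\to T(\Omega^+)$ is injective, $w'$ evaluates to $0$. Hence $w\in u(\Phi_r)$. Thus $Z$ presents the pair defined by $\mathcal P$ and $\Omega^+$.

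It remains to find $\mathcal P$ with $\mathcal P'=\mathcal P$, which we do by the usual chain argument. By Lemma \ref{coding}, an inclusion $\mathcal P\subseteq\mathcal R$ induces an injection $\mathcal P'\to\mathcal R'$ respecting all the data, and this operation preserves unions of chains. Put $\mathcal P_0=\varnothing$ and $\mathcal P_{n+1}=\mathcal P_n'$. We number the elements so that these injections are inclusions, always leaving infinitely many numbers unused. Then $\bigcup_n\mathcal P_n$ is as required.
\end{proof}

\section{Proof of Theorem A}
We now assemble the pieces. Fix $F$ and $S$ as in Proposition \ref{fuel} and the program of Proposition \ref{fixed}. Let $\Omega_1=(\omega,<)$ and $\Omega_{n+1}=\Omega_n^+$. These structures are rigid, and $|\Omega_n|=\beth_{n-1}$. For $n\geq1$ we use the notation of Chapter 4 with
$$\alpha_n=\omega\cdot n+2,\qquad \Gamma_n=\Gamma(\Omega_n),\qquad H_n=H(\Omega_n),\qquad J_n=Z(F_{\alpha_n}).$$

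\begin{proof}[Proof of Theorem A]
\emph{Step 1: the factors.} Choose a countable presentation of $(T_1,L_1)$. Proposition \ref{tower}, applied with a single index $k$, gives countable groups $Q\leq X$. By (L1) choose a finitely generated simple group $S_0$ with $\Out(S_0)=\Alt(5)^{(X/Q)}\rtimes X$. This group is an iterated extension of abelian and locally finite groups. It has no non-abelian free subgroup, so $S_0\not\cong S$.

Let $M_0^0\leq E_0$ be the preimage of the copy of $\Alt(5)$ at the coset $Q$, and let $(M^0_\alpha)$ be its normalizer tower. Then $M_0^0$ is finitely generated and perfect, and $M^0_{1+\alpha}$ is the preimage of $N_X^\alpha(Q)$. We define
$$G=F\times M^0_0.$$
For $n\geq1$ let $(M^n_\alpha)_{\alpha\geq\alpha_n+5}$ be the normalizer tower in $E_n$ that starts at $NAR\,C_{\Aut(\Gamma_n)}(H_n)$. By Lemma \ref{graph}(iii) it follows the normalizer tower of the centralizer of $H_n$ in $\Aut(\Gamma_n)=\widehat X\times\widetilde X$.

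By Propositions \ref{tower} and \ref{fixed}, for each $n\geq0$ we have compatible homomorphisms $\pi_n\colon M^n_\alpha\to\Pi(Z)$, where $Z$ presents $(T_{n+1},L_{n+1})$. The image is trivial for $\alpha<\alpha_{n+1}$. It is $\Pi^j$ at time $\alpha_{n+1}+j$ for $0\leq j\leq4$, and it is constant afterwards. For $\alpha\geq1$ the kernel has a fixed $2$-perfect normal subgroup whose quotient is a $3$-group. Consequently,
\begin{equation}\label{ab}
\ab(M^n_{\alpha_{n+1}})=T_{n+1},\qquad \ab(M^n_\alpha)=0\quad\text{for }\alpha\neq\alpha_{n+1}.
\end{equation}

\emph{Step 2: the stages below $\omega^2$.} We show by induction that $G_\alpha=F_\alpha\times M_\alpha$ for a continuous increasing chain of tame groups $M_\alpha$. If this holds at $\alpha$, then Lemma \ref{product} and Proposition \ref{fuel} give $G_{\alpha+1}=F_{\alpha+1}\times M_{\alpha+1}$ with
\begin{equation}\label{next}
M_{\alpha+1}=\Hom(\ab(M_\alpha),Z(F_\alpha))\rtimes\Aut(M_\alpha).
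\end{equation}
Indeed, $\Aut(F_\alpha)$ acts trivially on $Z(F_\alpha)$ for $\alpha\geq2$, and for $\alpha\leq1$ the group of homomorphisms vanishes. In particular, if $M_\alpha$ is $2$-perfect, then $M_{\alpha+1}$ is its normalizer.

By \eqref{ab} and Lemma \ref{tame}(i) we get $M_\alpha=M_\alpha^0$ for $\alpha\leq\alpha_1$. Suppose that $M_{\alpha_n}=\prod_{i<n}M^i_{\alpha_n}$. The normalizer tower of this group is $Y_j=\prod_{i<n}M^i_{\alpha_n+j}$. Let $\rho$ be $\pi_{n-1}$ followed by $\Pi(Z)\to\Phi\to L_n$. Conditions (a) and (b) of Proposition \ref{five} hold by Step 1. For (c), the group $Y_1/Y_0$ maps onto $\Phi_1$ with kernel a $3$-group. The $\Z[1/2]$-module $\Phi_1$ acts on $T_n$ through a group of exponent $7$, so the kernel of its action is $2$-divisible. Thus (c) holds as well.

By \eqref{next} and Proposition \ref{five}, the next five groups are tame and $M_{\alpha_n+5}=\prod_{i\leq n}M^i_{\alpha_n+5}$. Using \eqref{ab} and Lemma \ref{tame}(i) again, we obtain
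$$M_\alpha=M_\alpha^0\times\dots\times M_\alpha^n\qquad\text{for }\alpha_n+5\leq\alpha\leq\alpha_{n+1}.$$
This continues the induction. In the limit, $M_{\omega^2}=\bigoplus_nM^n_{\omega^2}$. This is a full and $2$-perfect subgroup of $\prod_nE_n$.

\emph{Step 3: the stages beyond $\omega^2$.} Let $(M_\alpha)_{\alpha\geq\omega^2}$ be the normalizer tower of $M_{\omega^2}$ in $\prod_nE_n$. By induction,
\begin{equation}\label{sandwich}
\bigoplus_nM^n_\alpha\leq M_\alpha\leq\prod_nM^n_\alpha.
\end{equation}
All these groups are full. We check that they are $2$-perfect, so that by \eqref{next} they continue the chain. Put $B^0=M^0_{\omega^2}$. For $n\geq1$ let $B^n$ consist of the elements of $M^n_{\omega^2}$ with trivial component in $\widetilde X$. This group is built from $NAR$, a $3$-group and $\Pi(Z)$, so its width is bounded independently of $n$. Hence $\prod_nB^n$ is $2$-perfect. For $\alpha>\omega^2$ it is a normal subgroup of $M_\alpha$. The towers in the groups $\widehat X$ have stopped, so by \eqref{sandwich} the quotient embeds in the product of the groups $\widetilde X$, which has exponent $9$. Thus $M_\alpha$ is $2$-perfect, and $G_\alpha=F_\alpha\times M_\alpha$ for all $\alpha$.

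Since $|M^n_\alpha|\geq\beth_{n-1}$, we have $|G_\alpha|\geq\beth_\omega$ for $\alpha\geq\omega^2$. Finally, let $\omega^2\leq\alpha<\beth_\omega$, and choose $n$ with $\alpha<|\Omega_n|^+$. By Lemma \ref{long} the tower in $\widetilde X$ is still growing at time $\alpha$, so $M^n_\alpha\neq M^n_{\alpha+1}$. By \eqref{sandwich}, the map $G_\alpha\to G_{\alpha+1}$ is not surjective. Hence $\tau(G)\geq\beth_\omega$.
\end{proof}

\section{Applications}
In this last chapter we deduce the two corollaries and record what remains open. Let $G$ be the group of Theorem A.

\begin{proof}[Proof of Corollary B]
The group $G$ is finitely generated. Every cardinal obtained from $\aleph_0$ by finitely many of the two operations is smaller than $\beth_\omega$.
\end{proof}

Without replacement, the termination of the tower is expressed as follows: there are a well-ordered set and a system of groups indexed by it that starts at the given group, satisfies the defining recursion up to isomorphism, and reaches a centerless group all of whose automorphisms are inner.

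\begin{proof}[Proof of Corollary C]
The level $\mathrm V_{\omega+\omega}$ of the cumulative hierarchy is a model of ZC and contains a copy of $G$. It contains all subsets of its elements, so it is correct about well-orderings, automorphism groups and direct limits. A terminating tower of $G$ in this model would therefore be isomorphic to the true one and have length at least $\beth_\omega$. But every element of $\mathrm V_{\omega+\omega}$ has cardinality less than $\beth_\omega$.
\end{proof}

Our construction creates no new factor after stage $\omega^2$, although the center survives much longer. We do not know how far the growth can be continued.

\begin{question}
Is there a countable group $G$ with $\tau(G)\geq\beth_{\omega_1}$? Can $\tau(G)$ reach the least cardinal $\lambda$ with $\lambda=\beth_\lambda$?
\end{question}

\end{document}
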